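# Distance-Constrained Vehicle Routing Has No Constant-Factor Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distance-constrained vehicle routing problem (DVRP) asks for the fewest tours of length at most $D$, all through one depot, that cover $n$ clients in a metric space. Whether it has a constant-factor approximation is a long-standing open problem. We show that it does not unless P = NP, even in pseudopolynomial time. We also show that its configuration LP has integrality gap $\Theta(\log n)$, and we improve the best approximation ratio in terms of $D$ from $O(\log D/\log\log D)$ to $O((\log\log D)^2)$. Hence, unless P = NP, the best achievable ratio as a function of $D$ is $(\log\log D)^{\Theta(1)}$.

## 1. Introduction

A DVRP instance consists of a depot $o$, a set of $n$ clients, an integer-valued metric $d$, and an integer $D$ with $2d(o,v)\le D$ for every client $v$. A *tour* is a cycle through $o$ of length at most $D$. Let $\mathrm{OPT}$ be the least number of tours covering all clients. The configuration LP has one variable for each tour $\tau$:

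$$\mathrm{LP}=\min\Big\{\sum_\tau x_\tau:\ \sum_{\tau\ni v}x_\tau\ge1\text{ for every client }v,\ x\ge0\Big\}.$$

### Previous results

The worst-case study of DVRP goes back to Li, Simchi-Levi and Desrochers [9].

- Nagarajan and Ravi [12] gave an $O(\log\min\{n,D\})$-approximation.
- Friggstad and Swamy [7] obtained the ratio $O(\min\{\mathrm{OPT},\log D/\log\log D\})$, also relative to the LP. They call a constant factor for general metrics "a long-standing open problem".
- On trees, the known ratios are $2$ [12] and, in pseudopolynomial time, about $1.691$ [5].

A ratio below 2 is NP-hard, because deciding whether one tour suffices is the traveling salesman problem. To my knowledge, no superconstant hardness or integrality gap was known.

### New results

**Theorem 1 (hardness).** Let $\varepsilon>0$.

(a) For every sufficiently large fixed integer $D$, DVRP with length bound $D$ is NP-hard to approximate within $(\log\log D)^{1/5-\varepsilon}$. In particular, unless P = NP, no algorithm running in time $\mathrm{poly}(n,D)$ achieves a constant ratio.

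(b) Unless NP has deterministic quasipolynomial-time algorithms, no polynomial-time algorithm achieves ratio $(\log n)^{1/5-\varepsilon}$. Here distances are written in binary.

**Theorem 2 (integrality gap).** There is an infinite family of instances on which $\mathrm{OPT}/\mathrm{LP}$ is both $\Omega(\log n)$ and $\Omega(\log\log D)$.

The first bound is tight, since every set-cover LP has gap $O(\log n)$.

**Theorem 3 (algorithm).** For $D\ge4$, a solution with $O((\log\log D)^2)\cdot\mathrm{LP}$ tours can be found in polynomial time.

The approximability of the variant with rooted paths in place of tours differs by at most a factor 2 [12]. So the constant-factor question is settled for that variant too.

### The idea and related work

We split a tour at its farthest vertex, as Mömke and Zhou [11] also do in their lower bound for graphic capacitated routing. Both halves must cross every distance layer, so the tour costs twice its radius plus a remainder. They bound the remainder from below.

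In DVRP the cost is capped, so the same decomposition bounds the remainder from above. A detour therefore limits how far the tour can go afterwards. We design layers in which tours about to turn back are mobile, while tours that go much farther are nearly immobile. Every small solution must have few mobile tours somewhere, and there we make it solve a hard covering game. The algorithm uses the same split.

The remainder is called excess or regret in [2, 7], and grouping clients by slack is from [12]. Our hierarchy of fewer but more mobile vehicles is inspired by the weighted $k$-server gap example of Gupta, Kumar and Panigrahi [8]. The encoding of labels in Section 5 follows the style of the set-cover reductions [6, 10].

## 2. Cited tools

**Fact A (label cover [6, 13]).** There is a constant $\gamma\in(0,1]$ with the following property. Given $r\ge1$ and a SAT formula of size $N$, one can construct in time $N^{O(r)}$:

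- a bipartite graph $(U,V,E)$ with degree $3^r$ on $U$ and degree $5^r$ on $V$;
- label sets $\Sigma_U,\Sigma_V$ of sizes $7^r$ and $2^r$;
- maps $\pi_{uv}:\Sigma_U\to\Sigma_V$ for $uv\in E$.

A labeling $\varphi$ satisfies $uv$ if $\pi_{uv}(\varphi(u))=\varphi(v)$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise every labeling satisfies at most a $2^{-\gamma r}$ fraction of them.

**Fact B (expanders; see [1]).** For some constant degree and all sufficiently large $N$, one can construct in polynomial time a regular graph on $N$ vertices whose nontrivial normalized eigenvalues have absolute value at most $1/4$.

The *regret* of a path from $o$ to $v$ is its length minus $d(o,v)$. Shortcutting or truncating a path does not increase its regret.

**Fact C (regret rounding [7, Section 3]).** Let $R>0$. Suppose we are given a fractional cover of a set of clients by paths from $o$ of regret at most $R$, with total weight $k$. Then $O(k)$ such paths covering the set can be found in polynomial time.

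**Fact D (solving the LP).** A feasible solution of the configuration LP, with polynomial support and value $O(\mathrm{LP})$, can be found in polynomial time. This is the ellipsoid method with approximate separation [3], using a constant-factor orienteering algorithm [4], as in [7].

We use Fact B only through the next lemma.

**Lemma 4 (pairing).** There is a constant $d_0$ with the following property. For every set $W$ of even size, one can construct in polynomial time at most $d_0$ partitions of $W$ into pairs, called *pairings*. Whenever at most $1/4$ of the elements are marked, some pairing has both elements marked in at most $1/8$ of its pairs.

*Proof.* Split $W$ into two halves of size $N$. Join the halves by the bipartite double cover of the graph in Fact B, or by the complete bipartite graph if $N$ is small. Decompose this regular bipartite graph into perfect matchings.

Let $x,y$ be the marked fractions of the two halves. Then $\sqrt{xy}\le1/4$. By the expander mixing lemma, the fraction of edges with both ends marked is at most $xy+\sqrt{xy}/4\le1/8$. Some matching does at least as well as this average. ∎

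## 3. From covering games to vehicle routing

Fix positive integer *budgets* $k_1,\dots,k_\ell$ with $k_{m+1}\le k_m/2$.

A *game* on a finite set of *rails* is a rooted forest of depth at most $\ell$. Roots have depth 1, and every node counts as its own ancestor. Each node $z$ has

- a partition $P_z$ of the rails into *blocks*, where each block is a union of blocks of the parent's partition, if $z$ has a parent;
- a set $R_z$ of *requested* rails, possibly empty.

The *size* of the game is $\sum_z(1+|R_z|)$.

Let $A$ be a set of rails and $c\ge0$. An *$(A,c)$-solution* picks at most $ck_m$ blocks of $P_z$ at each node $z$ of depth $m$. Every rail of $R_z\setminus A$ must lie in a block picked at an ancestor of $z$.

A *fractional* solution instead puts nonnegative weights of total at most $ck_m$ on the blocks at each node of depth $m$. Every rail of $R_z\setminus A$ must receive total weight at least 1 from the ancestors of $z$.

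**Proposition 5.** Let $\Gamma_u$, $u\in U$, be games of size at most $T$ on rail sets $\Omega_u\subseteq\Omega$, with common budgets. Suppose they are colored with $\Delta$ colors so that games of equal color have disjoint rail sets. Let $L\ge2k_1$ be an integer and put $H=2\Delta LT$.

In time $\mathrm{poly}(|U|,|\Omega|,H)$ one can construct a DVRP instance with $n\le|U|LT$ and $D=(2H)^{H+1}$ such that:

(a) If $A\subseteq\Omega$ and every game has an $(A,1)$-solution, then $\mathrm{OPT}\le|A|+2L|U|$. Fractional solutions give the same bound on $\mathrm{LP}$.

(b) There are a set $A$ with $|A|\le2\,\mathrm{OPT}$ and numbers $c_u\ge0$ with $\sum_uc_u\le6\,\mathrm{OPT}/L$ such that every $\Gamma_u$ has an $(A,c_u)$-solution.

### Construction

We build a weighted graph and use its shortest-path metric on the depot and the clients. Put

$$\sigma_e=(2H)^{H+1-e}\qquad(0\le e\le H+1),$$

so that $D=\sigma_0$.

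Level 0 consists of the depot. For $1\le e\le H$, level $e$ has a vertex $(e,a)$ for each rail $a\in\Omega$. A *vertical* edge of length $(\sigma_{e-1}-\sigma_e)/2$ joins $(e,a)$ to $(e-1,a)$, where $(0,a)$ denotes the depot. Going straight up to level $e$ and back therefore costs $D-\sigma_e$.

Group the levels into *zones*: zone $j$ consists of levels $(j-1)T+1,\dots,jT$. Group the zones into $\Delta$ *epochs* of $2L$ consecutive zones, one epoch per color. The first $L$ zones in the epoch of a game's color are its *playing zones*.

List the nodes of each game in depth-first preorder. Replace each node $z$ by an *entry event*, followed by one *request event* $(z,a)$ for each $a\in R_z$. In every playing zone $j$ of the game, assign these events in order to consecutive levels. At the level $e$ of an event of $\Gamma_u$, do the following.

- **Entry of a node of depth $m$.** Join every two vertices $(e,a),(e,b)$ with $a,b\in\Omega_u$ by a *lateral* edge of *depth* $m$.
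- **Request $(z,a)$.** Make $(e,a)$ a client. For each ancestor $y$ of $z$, join $(e,a)$ to every other $(e,b)$ such that $a$ and $b$ share a block of $P_y$. These lateral edges have the depth of $y$.

A lateral edge of depth $m$ in zone $j$ has length $\sigma_{(j+2k_m)T}/H$. Zone $j+2k_m$ lies in the same epoch as zone $j$, because $2k_m\le L$. All lengths are positive integers with $O(H\log H)$ bits.

An *ascent* is a walk from the depot along which the level never decreases. Its *end zone* is the zone of its last vertex.

**Lemma 6 (splitting at the peak).** Split a nontrivial closed walk from the depot, of length at most $D$, at a vertex of highest level. Both halves, read from the depot, are ascents. If the walk uses a lateral edge of depth $m$ in zone $j$, their end zone is at most $j+2k_m$.

*Proof.* Let $p$ be the highest level. For each $e\le p$, the walk crosses between levels $e-1$ and $e$ a positive even number of times. Two crossings for every such $e$ cost $D-\sigma_p$ in total. This leaves at most $\sigma_p$ for everything else.

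Two further crossings would cost $\sigma_{e-1}-\sigma_e=(2H-1)\sigma_e>\sigma_p$. So each half crosses exactly once for each $e\le p$, and is an ascent.

With $q=j+2k_m$, the lateral edge has length $2\sigma_{qT+1}$. This is at most $\sigma_p$, so $p\le qT$. ∎

### Proof of Proposition 5(a)

For each $a\in A$, use one tour that goes straight up rail $a$ to level $H$ and back.

For each game $\Gamma_u$ and each of the $2L$ zones $i$ in its epoch, use one vehicle. It starts on a rail of $\Omega_u$, ascends to level $iT$, and returns straight down. In a playing zone $j$, vehicle $i$ has *class* $m$ if

$$k_m<i-j\le2k_m.$$

The classes are disjoint, and class $m$ has exactly $k_m$ vehicles. All of them traverse zone $j$.

At the entry event of a depth-$m$ node, the class-$m$ vehicles move to the picked blocks, one to each block. At a request $(z,a)$ in that node's subtree, a class-$m$ vehicle whose block contains $a$ moves to rail $a$. All these moves use depth-$m$ edges, and there are no other lateral moves. Every client on a rail outside $A$ is then visited.

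Vehicle $i$ uses at most one lateral edge per level. Each has length at most $\sigma_{iT}/H$, because $i\le j+2k_m$. Its total length is therefore at most $(D-\sigma_{iT})+\sigma_{iT}=D$.

Given fractional solutions, let each class-$m$ vehicle choose a block of weight $w$ with probability $w/k_m$ at each depth-$m$ entry event. Every client is visited by at least one tour in expectation. Setting $x_\tau$ to the expected number of copies of $\tau$ proves the bound on $\mathrm{LP}$. ∎

### Proof of Proposition 5(b)

Expand the optimal tours into walks in the graph, and split them into $2\,\mathrm{OPT}$ ascents by Lemma 6. Let $A$ be the set of rails on which these ascents start.

**Assigning ascents to games.** An ascent that uses a lateral edge ends in that edge's epoch, so all its lateral edges lie in one epoch. The games of that epoch have disjoint rail sets. Hence these edges all belong to a single game $\Gamma_u$, and the ascent never leaves $\Omega_u$. Assign it to $u$.

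Let $N_u$ ascents be assigned to $u$, and put $c_u=3N_u/L$. Then $\sum_uc_u\le6\,\mathrm{OPT}/L$.

**Choosing a zone.** Fix $u$. We claim that some playing zone $j$ has the following property for all $m$ simultaneously:

> $(*)$ At most $(2k_m+1)N_u/L$ ascents assigned to $u$ have end zone in $[j,j+2k_m]$.

This is the one-sided maximal inequality. Suppose every playing zone begins an interval that violates $(*)$. Take such an interval at the first playing zone, then another at the first zone after it, and continue until all playing zones are covered. These intervals are disjoint and contain at least $L$ zones in total. So more than $N_u$ assigned ascents end in them, a contradiction.

Fix a zone $j$ satisfying $(*)$.

**Reading off a solution.** Let $y$ be a node of depth $m$. For each ascent counted in $(*)$, pick the block of $P_y$ containing the rail on which it leaves the level of $y$'s entry event in zone $j$. Ignore ascents that do not get beyond that level. This picks at most $c_uk_m$ blocks.

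Let $a\in R_z\setminus A$. Let $X$ be an ascent that visits the client of $(z,a)$ in zone $j$, and let $q$ be its end zone. Since $a\notin A$, the ascent used a lateral edge in some zone $j'\le j$. By Lemma 6,

$$j\le q\le j'+2k_1\le j+2k_1.$$

In particular $j'$ and $j$ lie in the same epoch. Since $X$ visits $\Omega_u$, it is assigned to $u$.

Let $\mu\le\mathrm{depth}(z)$ be largest such that $q\le j+2k_\mu$, and let $y$ be the ancestor of $z$ at depth $\mu$. Then $X$ contributed a pick at $y$. Consider the part of $X$ after it leaves the entry level of $y$, up to the client. All events along this part belong to the subtree of $y$.

This part uses no lateral edge of depth greater than $\mu$. If $y=z$, it meets no such edge. Otherwise $q>j+2k_{\mu+1}$, and Lemma 6 forbids such edges.

So it uses only request edges of depth at most $\mu$. Each of them stays within a block of an ancestor of $y$, and hence within a block of $P_y$. Thus $a$ lies in the block that $X$ contributed at $y$. ∎

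## 4. The integrality gap

Along a path from a root of a game, call a rail *covered* if it lies in $A$ or in a block picked so far. Call a block *dead* if all its rails are covered. A union of blocks is dead only if each of them is dead.

*Proof of Theorem 2.* Let $k_m=2^{\ell-m}$. We define one game on $\ell k_1$ rails.

The root has the partition into singletons. A node of depth less than $\ell$ has one child for each pairing of its blocks given by Lemma 4, and that child merges the pairs. A node of depth $m$ thus has $\ell k_m$ blocks. Nodes of depth $\ell$ request all rails, and other nodes request none.

Apply Proposition 5 with $\Delta=1$ and $L=2k_1$. Giving every block weight $1/\ell$ is a fractional $(\emptyset,1)$-solution, so $\mathrm{LP}\le4k_1$.

Suppose $\mathrm{OPT}\le\ell k_1/24$. Then there is an $(A,\ell/8)$-solution in which $A$ contains at most $1/12$ of the rails. Walk down from the root, maintaining that at most $1/8$ of the blocks are dead on arrival at a node. The picks at the node raise this fraction to at most $1/4$. By Lemma 4, some child restores it to at most $1/8$. At depth $\ell$ some block is still not dead after the picks, a contradiction.

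Hence $\mathrm{OPT}/\mathrm{LP}>\ell/96$. The game has size $2^{O(\ell)}$, so $\log n=O(\ell)$ and $\log\log D=O(\ell)$. ∎

## 5. Hardness

### Parameters

Let $M\ge4$ be a power of two. Apply Fact A with the least $r$ such that

$$2^{-\gamma r}<\frac1{8M^{M^2+4}}. \tag{1}$$

Then $r=O(M^2\log M)$ and $2^r\ge M$. Set

$$g=4Mr,\qquad\ell=Mg+1,\qquad k_m=(2M)^{\ell-m}.$$

Identify $\Sigma_V$ with the field of size $2^r$. Compose each polynomial of degree less than $2M^2$ with a fixed map $\Sigma_V\to\{0,\dots,M-1\}$ whose fibers have equal size. Let $\mathcal F$ be the resulting family of functions, counted with multiplicity. Then

$$|\mathcal F|=2^{2M^2r}\ge M^{2M^2}.$$

For a random $f\in\mathcal F$, the values at any $2M^2$ distinct points are independent and uniform.

For each $v\in V$ and $f\in\mathcal F$, create a *pool* $\Omega_{v,f}$ of $Mk_1$ new rails. Let $\Omega$ be the union of all pools, and put

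$$K=|\Omega|/M=|V||\mathcal F|k_1.$$

For $u\in U$, let $\Omega_u$ be the union of the pools of the neighbors of $u$. For $Q\subseteq\Sigma_U$, call a pool $\Omega_{v,f}\subseteq\Omega_u$ *$Q$-eligible* if $f$ vanishes on $\pi_{uv}(Q)$.

### The game $\Gamma_u$

We describe the forest by a nondeterministic procedure. It maintains a partition of $\Omega_u$, initially into singletons. A node is identified with the sequence of choices made before it is created. Its parent is the previously created node, if there is one, and its partition is the current partition. Only the steps marked **choose** branch. All other steps follow a fixed rule.

Start with $Q=\emptyset$ and $m=1$. For $i=1,\dots,M$, perform the following *phase*.

1. **Choose** a $Q$-eligible pool $\Omega_{v,f}$ not used in an earlier phase. If there is none, halt. Merge its rails into $Mk_m$ blocks of equal size, and let $W$ be the set of these blocks. Put
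$$J=\{\alpha\in\Sigma_U:f(\pi_{uv}(\alpha))\ne0\}.$$
2. Repeat the following *round* $g$ times.
   - Split $W$ into groups $W_1,\dots,W_M$ of $k_m$ blocks each. Split $J$ into parts $J_1,\dots,J_M$ whose sizes differ by at most one.
   - Create a node with no requests. It has depth $m$.
   - **Choose** an index $t$ and one of the pairings of $W_t$ from Lemma 4. Merge the pairs, and let $W$ be the resulting set of $k_m/2=Mk_{m+1}$ blocks.
   - Replace $J$ by $J\setminus J_t$ and increase $m$ by one.
3. Let $B_i$ be the set of rails in the blocks of $W$, and leave these blocks unchanged for now. Put $J^{(i)}=J$ and add its elements to $Q$.

After all $M$ phases, merge each $B_i$ into a single block. Create a *final* node, of depth $\ell$, that requests $B_1\cup\dots\cup B_M$.

Informally, $J$ is the set of labels of $u$ under which the intended solution has not yet covered $W$.

The procedure has two properties that we need.

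**The sets $J^{(i)}$ are pairwise disjoint.** Eligibility makes $J$ disjoint from $Q$ at the start of each phase, and $J$ only shrinks.

**Always $|Q|\le M^2$.** While $|J|\ge M$, a round removes at least $\lfloor|J|/M\rfloor\ge|J|/(2M)$ labels. Since $7^r(1-\frac1{2M})^{g}\le7^r\exp(-2r)<1$, every phase ends with $|J|<M$.

### The routing instance

Each $u$ shares a neighbor with fewer than $15^r$ other vertices of $U$. Greedy coloring therefore gives the required coloring with $\Delta=15^r$. Let

$$L=\lceil K/|U|\rceil=\lceil(3/5)^r|\mathcal F|k_1\rceil.$$

Then $L\ge2k_1$ and $K\le L|U|\le2K$. Each game has size at most

$$T=\ell\,(3^r|\mathcal F|)^M\,(Md_0)^\ell\,(1+3^r|\mathcal F|Mk_1).$$

Apply Proposition 5. The numbers $\Delta$, $L$ and $T$ depend only on $M$. So does the resulting length bound, which we call $D_M$. Moreover,

$$\log H=O(M^5\log M),\qquad\log\log D_M=O(M^5\log M). \tag{2}$$

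### Completeness

**Lemma 7.** If the formula is satisfiable, then $\mathrm{OPT}\le5K$.

*Proof.* Let $\varphi$ satisfy all edges. Let $A$ be the union of the pools $\Omega_{v,f}$ with $f(\varphi(v))=0$. Then $|A|=K$.

Fix $u$ and let $\alpha=\varphi(u)$. At a node created in a round, pick the blocks of $W_t$ if $\alpha\in J_t$. This holds for at most one $t$, so at most $k_m$ blocks are picked.

We claim that whenever $\alpha\notin J$, all blocks of $W$ are dead. At the start of a phase, $\alpha\notin J$ means $f(\varphi(v))=0$, so the pool lies in $A$. After a round, $\alpha\notin J\setminus J_t$ means that either $\alpha\notin J$ already or $\alpha\in J_t$. In the second case $W_t$ has just been picked. This proves the claim.

At a final node, every $B_i$ with $\alpha\notin J^{(i)}$ is therefore dead. By disjointness at most one $B_i$ remains, and we pick it within the budget $k_\ell=1$.

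So every game has an $(A,1)$-solution. Proposition 5(a) gives $\mathrm{OPT}\le K+2L|U|\le5K$. ∎

### Soundness

**Lemma 8.** If $\mathrm{OPT}\le MK/1024$, then the formula is satisfiable.

*Proof.* Take $A$ and the numbers $c_u$ from Proposition 5(b). Then $|A|\le|\Omega|/512$, and the average of the $c_u$ is at most $6M/1024$. We use three definitions:

- $u\in U$ is *good* if $c_u\le M/32$;
- a pool is *light* if at most $1/16$ of its rails lie in $A$;
- $v\in V$ is *good* if more than half of its pools are light.

By Markov's inequality, at most $3/16$ of $U$ is not good. Likewise at most $1/32$ of the pools are not light, so at most $1/16$ of $V$ is not good. The graph is biregular, so at least half of its edges have two good ends.

**Step 1: a short list for each good $u$.** We show that there is $Q_u\subseteq\Sigma_U$ with $|Q_u|\le M^2$ such that at most $M$ light pools are $Q_u$-eligible.

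Suppose not. Then an unused eligible light pool exists in every phase. Fix an $(A,M/32)$-solution of $\Gamma_u$. We run the procedure, always choosing light pools, so that at most $1/8$ of the blocks of $W$ are dead before and after each round.

*Start of a phase.* Until now, the rails of the new pool have been singleton blocks. The nodes created so far picked at most

$$\frac M{32}\sum_{m'=1}^{\ell}k_{m'}\le\frac{Mk_1}{16}$$

blocks. The pool is light, so at most $1/8$ of its rails are covered. After merging into blocks of equal size, at most $1/8$ of the blocks are dead.

*A round.* The new node picks at most $Mk_m/32$ blocks, so at most $1/4$ of $W$ is now dead. Choose $t$ such that at most $1/4$ of $W_t$ is dead. By Lemma 4, some pairing leaves at most $1/8$ of the merged blocks dead.

*After phase $i$.* The set $B_i$ consists of $Mk_m$ blocks, where $m$ is the current value of the counter. At most $1/8$ of them are dead. They remain blocks until the final merge, and the intervening nodes pick at most

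$$\frac M{32}\sum_{m'\ge m}k_{m'}\le\frac{Mk_m}{16}$$

blocks. So $B_i$ still contains an uncovered rail on arrival at the final node.

This holds for all $M$ sets $B_i$, but the final node picks at most $M/32$ blocks. Some requested rail stays uncovered, a contradiction.

**Step 2: a short list for each good $v$.** Let $\mathcal K_v$ be the family of sets $S\subseteq\Sigma_V$ with $|S|\le M^2$ such that at most $M$ light pools $\Omega_{v,f}$ have $f$ vanishing on $S$. Since $v$ has more than $|\mathcal F|/2>M$ light pools, $\emptyset\notin\mathcal K_v$.

Put $s=4M^{M^2}$, and suppose that $S_1,\dots,S_s\in\mathcal K_v$ are pairwise disjoint. For a random $f\in\mathcal F$, let $Y$ count the sets $S_i$ on which $f$ vanishes. These events are pairwise independent, and $\mathbb E Y\ge sM^{-M^2}=4$. Chebyshev's inequality gives $\Pr[Y=0]\le1/\mathbb EY\le1/4$. The number of light pools of $v$ is then at most

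$$|\mathcal F|/4+sM\le|\mathcal F|/2,$$

which contradicts the goodness of $v$.

Let $\Lambda_v$ be the union of a maximal pairwise disjoint subfamily of $\mathcal K_v$. Then $|\Lambda_v|\le sM^2$, and $\Lambda_v$ meets every member of $\mathcal K_v$.

**Step 3: a labeling.** Let $uv$ be an edge with two good ends. Step 1 gives $\pi_{uv}(Q_u)\in\mathcal K_v$, so $\pi_{uv}(Q_u)$ meets $\Lambda_v$.

Label each vertex independently and uniformly from its list, or arbitrarily if the list is empty or undefined. Every edge with two good ends is satisfied with probability at least $1/(sM^4)$. So some labeling satisfies at least a fraction

$$\frac1{2sM^4}=\frac1{8M^{M^2+4}}$$

of the edges. By (1) and Fact A, the formula is satisfiable. ∎

### Proof of Theorem 1

By Lemmas 7 and 8, an approximation with ratio at most $M/5120$ decides satisfiability. By (2), the reduction takes time

$$N^{O(M^2\log M)}\cdot2^{O(M^5\log M)}.$$

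**(a)** Given a large fixed $D$, let $M$ be the largest power of two with $2D_M\le D$. Then $D<2D_{2M}$, so $\log\log D=O(M^5\log M)$ by (2). Hence $M/5120\ge(\log\log D)^{1/5-\varepsilon}$ for sufficiently large $D$.

To make the length bound exactly $D$, double all distances. Then add $\lfloor(D-2D_M)/2\rfloor$ to every distance from the depot. This preserves both the triangle inequality and the set of feasible tours. Since $M$ is fixed, the reduction takes polynomial time.

**(b)** Take $M=\Theta(\log N)$. The reduction takes quasipolynomial time, and $\log n=O(M^5\log M)$. Hence $M/5120\ge(\log n)^{1/5-\varepsilon}$ for large $N$. ∎

## 6. The algorithm

The *slack* of a client $v$ is $\sigma(v)=D-2d(o,v)$. Its *scale* is the integer $i\ge0$ with

$$2^{i-1}\le\sigma(v)+\tfrac12<2^i.$$

The scale of a tour is the scale of a client $t$ on it that is farthest from the depot. This is the smallest scale among its clients. Splitting the tour at $t$ gives two paths from $o$ whose regrets sum to at most $\sigma(t)$. So both halves of a tour of scale $i$ have regret less than $2^i$.

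*Proof of Theorem 3.* Compute a solution $x$ by Fact D. Choose $h=O(\log\log D)$ such that all scales lie in $\{0,\dots,2^{h-1}-1\}$, and consider the dyadic subintervals of this range. Each scale lies in exactly $h$ of them, and each prefix of the range is a disjoint union of at most $h$ of them. For a dyadic interval $I$, let $x(I)$ be the total weight of the tours with scale in $I$.

**Assigning clients.** A client $v$ of scale $i$ is covered only by tours with scale in $\{0,\dots,i\}$. In the dyadic decomposition of this prefix, the tours of some interval $I$ therefore cover $v$ with weight at least $1/h$. Assign $v$ to one such $I$. Let $C_I$ be the set of clients assigned to $I$. Every client of $C_I$ has scale at least $\max I$.

**Covering one set.** Fix $I$ with $C_I\ne\emptyset$, and put $i=\max I$. Split every tour $\tau$ with scale in $I$ into its two halves. Shortcut the halves to $C_I$ and give each weight $hx_\tau$. This is a fractional cover of $C_I$ by paths of regret at most $2^i$, with total weight $2h\,x(I)$. Fact C turns it into $O(h\,x(I))$ such paths.

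The regret of a prefix never decreases along a path. Cut each path just before the first client at which this regret exceeds $2^{i-1}$, if there is one. Connect the second piece directly to the depot. Both pieces have regret at most $2^{i-1}$.

A piece that ends at $v\in C_I$ has regret at most $2^{i-1}\le\sigma(v)+\frac12$. Regrets are integers, so its regret is at most $\sigma(v)$. Returning directly from $v$ to the depot gives a tour of length at most $2d(o,v)+\sigma(v)=D$.

**Counting.** The total number of tours is

$$\sum_IO(h\,x(I))=O(h^2)\sum_\tau x_\tau=O((\log\log D)^2)\cdot\mathrm{LP}.\qquad∎$$

## 7. What remains open

The exact exponents are not determined. Under the assumptions of Theorem 1, the exponent of $\log\log D$ in the best achievable ratio lies between $1/5$ and $2$. The exponent of $\log n$ lies between $1/5$ and $1$. By Theorem 2, any ratio $o(\log n)$ needs a lower bound stronger than the configuration LP.
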